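# A log-sum reweighting approach to exact tensor completion without incoherence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a bound on the multilinear rank is all that is needed to complete almost all of a tensor, exactly and in polynomial time. For order $k\ge3$, side length $n$ and rank $r$, a uniform random sample of $(r/\gamma)^{C}n^{k/2}\log^2n$ entries suffices to recover every rational tensor outside a fraction $\gamma$ of the slices of each mode, where $C$ depends only on $k$. The sample size does not depend on coherence, condition number or bit length. One sample serves all tensors, and an adversary may alter a fraction $(\gamma/r)^{C}$ of the observations. The estimator alternates a semidefinite program with a rescaling of the slices, chosen by minimizing a log-sum objective. Complete recovery follows when the mode spaces contain no sparse vectors. We also extend the method to an explicit sampling pattern with $(r/\gamma)^Cn$ entries.

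## 1. Introduction

Suppose that a real tensor $T$ of fixed order $k\ge3$, indexed by $[n]^k$, is observed through
$$
y_e=T(e)+\varepsilon_e,\qquad e\in\Omega, \tag{1.1}
$$
where $\Omega$ is a list of positions and $\varepsilon_e$ is an error. Most errors are zero or small, but some may be arbitrary. Tensor completion is the problem of recovering $T$ from (1.1) when $T$ has low rank and $|\Omega|$ is far smaller than $n^k$. A tensor with one nonzero entry has rank one and cannot be recovered. The usual response is to assume *incoherence*, which requires the singular vectors of $T$ to be spread evenly over their coordinates.

We ask what can be recovered efficiently when only the rank is bounded. The answer is everything outside a small fraction of the slices. For constant rank, $O(n^{k/2}\log^2n)$ random entries suffice, even with a constant fraction of gross errors. This matches the exponent of $n$ known for incoherent tensors. If the mode spaces of $T$ contain no sparse vectors and the data are exact, all of $T$ can be recovered.

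Polynomial-time completion of third-order tensors from about $n^{3/2}$ random entries was established by Jain and Oh [14], Potechin and Steurer [20], Xia and Yuan [23], Cai et al. [5] and Liu and Moitra [19]. These results assume incoherence, as does the recent work of Li and Ng [18]. Barak and Moitra [4] treat sums of bounded rank-one terms, with a sample size that grows polynomially in the inverse accuracy. Gomez-Leos and López [11] dispense with incoherence for rank-one tensors without zero entries. Their method takes logarithms of the entries and is specific to rank one.

The closest earlier work is that of Kelner, Li, Liu, Sidford and Tian [15]. They posed the corresponding question for matrices, and completed 99% of the rows and columns of any low-rank matrix from an almost linear number of entries. Applied to an unfolding of $T$, their theorem needs $n^{\lceil k/2\rceil+o(1)}$ entries, which is $n^{2+o(1)}$ when $k=3$. Its sample size also grows with the number of bits of accuracy, it concerns one fixed matrix, and it does not correct gross errors. For deterministic sampling, Harris and Zhu [13] proved mean squared error bounds from $O(n)$ entries on expander walks, using an estimator whose computational complexity they left open. We obtain exact recovery on most slices from the same pattern in polynomial time.

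Our method gives each slice its own scale. In every round it estimates the rescaled residual to constant accuracy, restores the rank and chooses new scales. A round can fail on a small set of slices that the algorithm does not know. Discarding such sets would force the sample size to grow with the number of rounds. Instead, a failed slice receives a coarser scale, and a single log-sum objective pays for all failures.

Several ingredients come from earlier work. Log-sum and log-determinant functions were used as surrogates for sparsity and rank by Candès, Wakin and Boyd [6] and Fazel, Hindi and Boyd [9]. Row weighting for coherent matrix completion was proposed by Wang, Zhang and Zhang [22], and our analysis uses a reweighting theorem of Cohen et al. [7]. The constant-accuracy step relaxes the atomic norm of Ghadermarzy, Plan and Yilmaz [10], and its analysis follows the Cauchy–Schwarz argument of [2, 4].

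Section 2 fixes notation and Section 3 describes the estimator. Section 4 states the recovery guarantees, and Section 5 treats deterministic sampling. Section 6 discusses limitations. The longer proofs are in the appendices.

## 2. Notation

Let $n\ge2$ and $N=n^k$. The letter $C$ denotes positive constants that depend only on $k$. Put $\log_+a=\log\max(1,a)$. Products and quotients of tensors are entrywise. We use the normalized norms
$$
\|X\|^2=\frac1N\sum_{e\in[n]^k}X(e)^2,\qquad \|X\|_\Omega^2=\frac1{|\Omega|}\sum_{e\in\Omega}X(e)^2,
$$
where repeated positions in $\Omega$ are counted with multiplicity. The operator, Frobenius and nuclear norms of a matrix are written $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_*$.

The *slice* $(j,i)$ is the set of positions with $e_j=i$. Let $M_j(X)$ be the $n\times n^{k-1}$ matrix whose $i$th row lists the entries of $N^{-1/2}X$ on this slice, so that $\|M_j(X)\|_F=\|X\|$. Its column space is the $j$th *mode space* of $X$. We say that $X$ has *rank at most $r$* if all its mode spaces have dimension at most $r$. This is the multilinear rank, which never exceeds the CP rank. It cannot increase when a linear map is applied to a mode.

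A *$\gamma$-box* is a set $G=G_1\times\cdots\times G_k$ with $|G_j|\ge(1-\gamma)n$ for every $j$. Its indicator tensor is $1_G$.

Choose bases $(f_{j,a})_a$ of the mode spaces of $X$ that are orthonormal for the inner product $n^{-1}\sum_if(i)g(i)$. Then
$$
X=\sum_{a_1,\dots,a_k}c_{a_1\cdots a_k}\,f_{1,a_1}\otimes\cdots\otimes f_{k,a_k},\qquad \sum c_{a_1\cdots a_k}^2=\|X\|^2. \tag{2.1}
$$
The *leverage functions* of $X$ are $h_j(i)=\sum_af_{j,a}(i)^2$. The average of $h_j$ is the dimension of the $j$th mode space, and Cauchy–Schwarz gives
$$
X(e)^2\le\|X\|^2\prod_jh_j(e_j). \tag{2.2}
$$

## 3. The method

The estimator uses tuning parameters $\lambda,\delta,b,\theta$, which are specified in Section 3.3.

### 3.1. The log-sum formulation

Given a resolution $\tau>0$ and $x=(x_{ji})\in[0,\infty)^{k\times n}$, define the weight tensor
$$
w(e)=\tau\exp(x_{1e_1}+\cdots+x_{ke_k}).
$$
Division by $w$ rescales slices and therefore preserves rank. For a candidate tensor $Z$, let
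$$
\begin{aligned}
L(Z,x;\tau)={}&\frac1n\sum_{j,i}x_{ji}+\frac{2}{\theta|\Omega|}\sum_{e\in\Omega}\log_+\frac{|y_e-Z(e)|}{w(e)}\\
&+\frac2\lambda\sum_{j=1}^k\log\det\bigl(I+M_j(Z/w)M_j(Z/w)^T\bigr).
\end{aligned}\tag{3.1}
$$
All three terms are nonnegative. Divided by $\log(1/\tau)$, the last two sums tend, as $\tau\to0$, to the number of misfitted observations and the sum of the mode dimensions of $Z$. The first term is the price of keeping some slices at a coarser resolution.

**Proposition 3.1.** *The function $L$ is convex in $x$, and each summand in its last two terms is nonincreasing in every $x_{ji}$. Suppose that $\lambda\ge2$ and that $x$ minimizes $L(Z,\cdot\,;\tau)$ to within $1/(\lambda n)$. Then:*

(a) *At most $\theta|\Omega|$ observations satisfy $|y_e-Z(e)|>2w(e)$.*

(b) *For each $j$, every row $m_i^T$ of $M=M_j(Z/w)$ satisfies $m_i^T(I+M^TM)^{-1}m_i\le\lambda/n$.*

*Proof.* By the Cauchy–Binet formula, $\det(I+MM^T)$ is the sum of the squares of all minors of $M$, including the empty minor. Each minor is a constant times the exponential of a linear form in $x$ with nonpositive coefficients. This gives convexity and monotonicity for the third term. Both properties are immediate for the second.

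Now increase one coordinate $x_{ji}$ by $\log2$. The first term rises by $(\log2)/n$. If slice $(j,i)$ contains more than $\theta|\Omega|/n$ observations with $|y_e-Z(e)|>2w(e)$, the second term falls by more than $2(\log2)/n$. This contradicts near-optimality. Summing over the slices of one mode proves (a).

The same change halves $m_i$, and so multiplies $\det(I+M^TM)$ by $1-\frac34m_i^T(I+M^TM)^{-1}m_i$. If (b) failed, the third term would fall by more than $3/(2n)$, again a contradiction. ∎

### 3.2. Tensor estimation

Call a set $\mathcal K$ of tensors *admissible* if it is compact, convex and symmetric, its members have entries in $[-1,1]$, and it contains every $f_1\otimes\cdots\otimes f_k$ with $\|f_j\|_\infty\le1$. Call it *tractable* if convex quadratic functions can be minimized over it, to any prescribed additive accuracy, in polynomial time.

For random sampling we use the following set $\mathcal K_0$. If $k=2q$, it consists of the tensors with entries in $[-1,1]$ whose $n^q\times n^q$ unfolding has nuclear norm at most $n^q$.

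If $k=2q+1$, write a position as $(i,a,c)$ with $a,c\in[n]^q$, and let $X_i$ be the vector $(X(i,a,c))_{a,c}$. Then $X\in\mathcal K_0$ if some symmetric matrix $Y$ satisfies
$$
Y\succeq X_iX_i^T\ \text{ for all }i,\qquad \operatorname{diag}Y\le1,\qquad \|Y^\sharp\|_*\le n^{2q}, \tag{3.2}
$$
where $Y^\sharp_{(a,a'),(c,c')}=Y_{(a,c),(a',c')}$. For a product $f\otimes u\otimes v$ of vectors with entries in $[-1,1]$, one can take $Y=(u\otimes v)(u\otimes v)^T$, since then $Y^\sharp=(u\otimes u)(v\otimes v)^T$. In both cases $\mathcal K_0$ is admissible, and it is tractable by semidefinite programming.

Let $\Lambda$ be the least power of two with $\Lambda\ge\max(1,\max_e|y_e|)$. Put $\tau_t=2^{-t}\Lambda$ and $Z_0=0$. Round $t=0,1,\dots$ has three steps.

1. **Reweighting.** Choose $x^{(t)}$ minimizing $L(Z_t,\cdot\,;\tau_t)$ to within $1/(\lambda n)$, and let $w$ be its weight tensor. For $t=0$ take $x^{(0)}=0$, which gives $L=0$.

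2. **Fitting.** Put $z_e=(y_e-Z_t(e))/w(e)$ if this number lies in $[-2,2]$, and $z_e=0$ otherwise. Choose $\widehat X\in3b\mathcal K$ minimizing $\|X-z\|_\Omega^2$ to within $\delta$.

3. **Truncation.** Put $D=Z_t/w+\widehat X$. Choose $A^+$ of rank at most $r$ such that
$$
\|D-A^+\|\le\sqrt k\,\min_{\operatorname{rank}X\le r}\|D-X\|+\delta, \tag{3.3}
$$
and set $Z_{t+1}=wA^+$.

The truncated higher-order singular value decomposition [8] achieves (3.3). It projects each mode onto the $r$ leading left singular vectors of $M_j(D)$. Its squared error is at most the sum of the $k$ squared errors of these matrix truncations.

### 3.3. Choosing tuning parameters

Given $r\ge1$ and $\gamma\in(0,1/2]$, set
$$
\lambda=\lceil C_0r^2/\gamma^4\rceil,\qquad \delta=\lambda^{-2k},\qquad b=\lambda^{2k^2},\qquad \theta=\lambda^{-5k^2},\qquad \eta=\theta/\lambda, \tag{3.4}
$$
where $C_0$ is a sufficiently large constant depending only on $k$. The number $\eta$ is the tolerated fraction of gross errors. None of these quantities depends on $n$ or on the number of rounds. We will use the inequalities
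$$
(2r)^k\delta^{-k/2}\le b,\qquad \theta b^2\le\delta,\qquad \lambda\delta\le\tfrac12. \tag{3.5}
$$

### 3.4. A toy example

Let $k=3$ and $T(i,j,l)=2^{i+j+l}+3^{i+j+l}$. Each mode space is spanned by $(2^i)_i$ and $(3^i)_i$. One coordinate carries at least $8/9$ of the squared norm of the second vector, so the coherence is of order $n$, the largest order possible. The entries also have up to order $n$ bits. A method that draws fresh observations for each bit of accuracy therefore loses a further factor of $n$.

However, a nonzero vector in a mode space has at most one zero coordinate. Theorem 4.3 thus recovers $T$ from $O(n^{3/2}\log^2n)$ random entries. The same holds after the slices are permuted and multiplied by arbitrary unknown nonzero rationals.

## 4. Recovery analysis

We give three results. The first is deterministic and bounds the error of the iterates. The second verifies its hypothesis for random samples. The third passes from partial to complete recovery.

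### 4.1. Partial recovery

**Assumption 1.** The set $\mathcal K$ is admissible, and $\bigl|\|X\|_\Omega^2-\|X\|^2\bigr|\le\theta$ for every $X\in\mathcal K$.

**Assumption 2.** The tensor $T$ has rank at most $r$, and $|\varepsilon_e|\le\sigma$ for all but at most $\eta|\Omega|$ observations.

Assumption 1 concerns only the sampling pattern, and it asks only for constant accuracy on bounded tensors. Assumption 2 allows both $T$ and the errors to depend on $\Omega$. We call an observation *corrupted* if $|\varepsilon_e|>\sigma$.

**Theorem 4.1.** *Under Assumptions 1 and 2, let $t\ge1$ satisfy $\sigma\le\lambda^{-k}\tau_t$. Then there is a $\gamma$-box on which*
$$
|Z_t(e)-T(e)|\le2^{-(1-\gamma)t}\Lambda. \tag{4.1}
$$
*If $\mathcal K$ is tractable and the data are rational, $Z_t$ can be computed deterministically in time polynomial in $n$, $r/\gamma$, $t$ and the input length.*

The error bound is proved in Appendix A and the running time in Appendix B. As in [15], the algorithm does not identify the box. When $\sigma>0$, the largest permitted $t$ gives an error of at most $2\lambda^k\sigma(\Lambda/\sigma)^\gamma$.

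**Corollary 4.1.** *Suppose that Assumptions 1 and 2 hold with $\sigma=0$, with rational data and a tractable $\mathcal K$. Suppose also that the entries of $T$ are fractions with denominators at most $2^\ell$, for a given $\ell$. Then a tensor equal to $T$ on a $\gamma$-box can be computed in time polynomial in $n$, $r/\gamma$, $\ell$ and the input length.*

*Proof.* Take $t=2(\log_2\Lambda+2\ell+2)$, so that (4.1) is at most $2^{-2\ell-2}$. Using continued fractions, round each entry of $Z_t$ to the nearest fraction with denominator at most $2^\ell$. Distinct such fractions differ by at least $2^{-2\ell}$, so the result is correct on the box. ∎

### 4.2. Random sampling

**Theorem 4.2.** *Let $\Omega$ contain each position independently with probability*
$$
p\ge\min\bigl\{1,\ (r/\gamma)^Cn^{-k/2}\log^2n\bigr\}.
$$
*With probability at least $1-e^{-n}$, Assumption 1 holds for $\mathcal K_0$. On this event, Theorem 4.1 and Corollary 4.1 apply simultaneously to all tensors of rank at most $r$ and all choices of at most $(\gamma/r)^C|\Omega|$ corrupted observations.*

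The proof is in Appendix C.

### 4.3. Complete recovery

**Assumption 3.** Every nonzero vector in a mode space of $T$ has at least $\Delta n$ nonzero coordinates, where $0<\Delta\le1$.

This condition is unaffected by rescaling slices. Factors in general position satisfy it with $\Delta=1-(r-1)/n$. It is also weaker than incoherence: if all leverage functions are at most $\mu r$, then it holds with $\Delta=1/(\mu r)$.

**Theorem 4.3.** *Fix a tensor $T$ of rank at most $r$ that satisfies Assumption 3 and has rational entries of at most $\ell$ bits. Observe each entry without error, independently with probability*
$$
p\ge\min\bigl\{1,\ (2r/\Delta)^Cn^{-k/2}\log^2n\bigr\}.
$$
*A randomized algorithm, running in time polynomial in $n$, $r/\Delta$ and $\ell$, outputs $T$ with probability at least $1-1/n$.*

The proof is in Appendix D.

## 5. An extension to deterministic sampling

Take a $d$-regular multigraph on $[n]$ whose transition matrix has norm at most $\epsilon_0$ on vectors with zero sum. Following [13], let $\Omega$ list its $nd^{k-1}$ walks $(e_1,\dots,e_k)$.

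Let $\mathcal K_1$ consist of the tensors that admit, for every $j<k$, a representation
$$
X(e)=\langle u(e_1,\dots,e_j),\,v(e_{j+1},\dots,e_k)\rangle \tag{5.1}
$$
by vectors of Euclidean norm at most one. This set is an intersection of unit balls of matrix max-norms. It is therefore admissible, and it is tractable by semidefinite programming.

**Theorem 5.1.** *For every $n$, $r$ and $\gamma\in(0,1/2]$, one can construct in deterministic polynomial time a list of at most $(r/\gamma)^Cn$ positions that satisfies Assumption 1 for $\mathcal K_1$. Hence Theorem 4.1 and Corollary 4.1 hold on this list for all tensors of rank at most $r$.*

*Proof.* We split the walk one step at a time, as in [1]. Under the law $\pi_j$, let $e_1,\dots,e_j$ be independent and uniform, and let the remaining coordinates follow a random walk from $e_j$. Thus $\pi_1$ is uniform on $\Omega$ and $\pi_k$ is uniform on $[n]^k$.

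For $X\in\mathcal K_1$, the tensor $X^2$ has the representation (5.1) with vectors $u\otimes u$ and $v\otimes v$. Let $\bar u(e_j)$ and $\bar v(e_{j+1})$ be their conditional means given $e_j$ and $e_{j+1}$, respectively. These means have norm at most one and are the same under $\pi_j$ and $\pi_{j+1}$. Under either law,
$$
\mathbb E X(e)^2=\mathbb E\langle\bar u(e_j),\bar v(e_{j+1})\rangle.
$$
The pair $(e_j,e_{j+1})$ is a random edge under $\pi_j$ and an independent pair under $\pi_{j+1}$. The spectral bound, applied coordinatewise and followed by Cauchy–Schwarz, shows that the two expectations differ by at most $\epsilon_0$. Assumption 1 therefore holds if $\epsilon_0\le\theta/k$.

A suitable power of an explicit constant-degree expander on $n$ vertices [3] achieves this with $d\le\theta^{-C}$. For bounded $n$, use the complete graph with loops. ∎

## 6. Concluding remarks

Exceptional slices cannot be avoided without a condition such as Assumption 3, as the tensor with one nonzero entry shows. Lowering the exponent $k/2$ in Theorem 4.2 would give an algorithm for planted noisy $k$-XOR with $n^{k/2-c}$ equations, since that problem is the case $T=f^{\otimes k}$ with $f\in\{-1,1\}^n$ and random sign errors. No such polynomial-time algorithm is known; see [4] for the related refutation barrier. We do not prove a computational lower bound.

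We have not optimized the dependence on $r$ and $\gamma$. The powers in (3.4) are too large for practical use, and the earlier results for incoherent tensors depend much more mildly on the rank. Whether that dependence can be matched without incoherence remains open.

## Appendix A. Proof of the error bound in Theorem 4.1

We analyze one round, writing $Z,x,\tau,w$ for its variables and $Z^+$ for its output. Assume that $\sigma\le\lambda^{-k}\tau$, so that $\sigma/w(e)\le\sqrt\delta$ at every position. Put
$$
A=Z/w,\qquad R=(T-Z)/w.
$$
These tensors have ranks at most $r$ and $2r$, respectively. In this appendix the constants $C$ do not depend on $C_0$, which is chosen last.

We use Theorem 2 of Cohen et al. [7], with all leverage bounds equal to $2r/(\delta n)$. It takes the following form.

**Lemma A.1** ([7]). *Let $U\subseteq\mathbb R^n$ have dimension at most $2r$. There is a vector $d\in[0,1]^n$, equal to one outside at most $\delta n$ coordinates, such that every $f\in\operatorname{diag}(d)U$ satisfies*
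$$
\|f\|_\infty^2\le\frac{2r}{\delta}\cdot\frac1n\sum_if(i)^2.
$$

The first step is to show that the fit is accurate on a large box, although $R$ may be enormous elsewhere.

**Lemma A.2.** *There is a $\delta$-box $G$ such that $R_G=R\,1_G$ satisfies $\|R_G\|\le3$ and $\|\widehat X-R_G\|\le C\sqrt\delta$.*

*Proof.* Apply Lemma A.1 to each mode space of $R$, obtaining vectors $d_1,\dots,d_k$. Put
$$
G_j=\{i:d_j(i)=1\},\qquad S=R\,(d_1\otimes\cdots\otimes d_k).
$$
In the expansion (2.1) of $S$, the absolute values of the coefficients sum to at most $(2r)^{k/2}\|S\|$. Each basis vector has maximum norm at most $(2r/\delta)^{1/2}$. By (3.5), $S\in b\|S\|\mathcal K$. Multiplying the basis vectors by the indicators of the sets $G_j$ shows that $R_G=S\,1_G$ also lies in $b\|S\|\mathcal K$.

Call an observation *regular* if it is uncorrupted and $|y_e-Z(e)|\le2w(e)$. By Proposition 3.1(a), the irregular observations form a fraction at most $\theta+\eta\le2\theta$. At a regular observation, $|S(e)|\le|R(e)|\le2+\sqrt\delta$. Assumption 1 gives
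$$
\|S\|^2\le\|S\|_\Omega^2+\theta b^2\|S\|^2\le(2+\sqrt\delta)^2+3\theta b^2\|S\|^2.
$$
Since $\theta b^2\le\delta$ and $\delta$ is small, $\|S\|\le3$. Hence $\|R_G\|\le3$, and $R_G$ is feasible in the fitting step.

Applying Assumption 1 to $1_G$ shows that at most a fraction $k\delta+\theta$ of the observations lie outside $G$. At these observations, $|R_G(e)-z_e|\le2$. At regular observations in $G$, the difference is at most $\sqrt\delta$. At every observation it is at most $3b+2$. Therefore
$$
\|R_G-z\|_\Omega^2\le4(k\delta+\theta)+\delta+2\theta(3b+2)^2\le C\delta.
$$
Near-optimality of $\widehat X$ now gives $\|\widehat X-R_G\|_\Omega^2\le C\delta$. Finally, $\widehat X-R_G\in6b\mathcal K$, so Assumption 1 yields
$$
\|\widehat X-R_G\|^2\le C\delta+36b^2\theta\le C\delta.\qquad∎
$$

The truncation acts on all of $D$, including the slices outside $G$. The log-determinant term in (3.1) prevents these slices from spoiling it.

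**Lemma A.3.** *The tensors $V=A^+-A$ and $H=(T/w-A^+)1_G$ have rank at most $2r$, and*
$$
\|V\|\le4,\qquad \|H\|\le\tfrac14\lambda^{-k/2}.
$$

*Proof.* The rank bounds are immediate. We construct a tensor of rank at most $r$ close to $D$.

Fix $j$, and split $M=M_j(A)$ into the rows $M_G$ indexed by $G_j$ and the remaining rows $M_B$. Put $\beta=\lambda\delta\le1/2$. Proposition 3.1(b) says that $m_im_i^T\preceq(\lambda/n)(I+M^TM)$. Summing over the at most $\delta n$ rows of $M_B$ and rearranging gives
$$
M_B^TM_B\preceq2\beta(I+M_G^TM_G).
$$
Let $P=(I+M_G^TM_G)^{-1}$ and $F=M_BPM_G^T$. Then $\|M_BP^{1/2}\|_{\rm op}\le\sqrt{2\beta}$, while $P^{1/2}$ and $P^{1/2}M_G^T$ have operator norm at most one. Since $M_B$ has rank at most $r$,
$$
\|F\|_{\rm op}\le\sqrt{2\beta},\qquad \|M_B-FM_G\|_F=\|M_BP\|_F\le\sqrt{2\beta r}. \tag{A.1}
$$

Let $E_j$ be the linear map on mode $j$ that keeps the coordinates in $G_j$ and replaces the others by $F$ applied to the kept coordinates. It differs from the coordinate projection onto $G_j$ by at most $\sqrt{2\beta}\le1$ in operator norm. By (A.1), $\|E_jA-A\|\le\sqrt{2\beta r}$.

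Put $E=E_1\cdots E_k$. This map reads only entries in $G$, so $ER=ER_G$. Telescoping over the modes gives
$$
\|EA-A\|\le C\sqrt{\beta r},\qquad \|ER-R_G\|\le C\sqrt\beta\,\|R_G\|.
$$
The tensor $E(T/w)=EA+ER$ has rank at most $r$. By Lemma A.2, it lies within $C\sqrt{\beta r}$ of $D=A+\widehat X$. Hence (3.3) gives $\|D-A^+\|\le C\sqrt{\beta r}$.

Now
$$
V=\widehat X-(D-A^+),\qquad H=(R_G-\widehat X)1_G+(D-A^+)1_G.
$$
Thus $\|V\|\le3+C\sqrt{\beta r}$ and $\|H\|\le C\sqrt{\beta r}$. Since $\lambda^k\beta r=r\lambda^{1-k}\le1/\lambda$, both claims hold when $C_0$ is large. ∎

We next show that halving the resolution costs very little.

**Lemma A.4.** *There is a $(5r/\lambda)$-box on which $|T-Z^+|\le w/4$. Moreover, some $x^+\ge0$ satisfies*
$$
L(Z^+,x^+;\tau/2)\le L(Z,x;\tau)+\frac{Cr\log\lambda}{\lambda}. \tag{A.2}
$$

*Proof.* Let $h_j$ and $v_j$ be the leverage functions of $H$ and $V$. Each has average at most $2r$. Call slice $(j,i)$ *exceptional* if $i\notin G_j$, or $h_j(i)>\lambda$, or $v_j(i)>\lambda$. In each mode, the exceptional slices form a fraction at most $\delta+4r/\lambda\le5r/\lambda$.

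If $e$ lies in no exceptional slice, (2.2) and Lemma A.3 give
$$
\frac{|T(e)-Z^+(e)|}{w(e)}=|H(e)|\le\frac14,\qquad |V(e)|\le4\lambda^{k/2}. \tag{A.3}
$$
This proves the first claim.

Put $g_j(i)=16\lambda^{k/2}\sqrt{1+v_j(i)}$ on exceptional slices and $g_j(i)=1$ otherwise. Define
$$
x^+_{ji}=x_{ji}+\log g_j(i),\qquad g=g_1\otimes\cdots\otimes g_k.
$$
The new weight tensor is $w^+=wg/2$. We bound the change in each term of (3.1).

*The first term.* The tangent to the logarithm at $\lambda$ gives $\log(1+v)\le\log\lambda+(1+v)/\lambda$. The increase is therefore at most
$$
k\Bigl(\frac{5r}{\lambda}\log\bigl(16\lambda^{(k+1)/2}\bigr)+\frac{1+2r}{2\lambda}\Bigr)\le\frac{Cr\log\lambda}{\lambda}.
$$

*The second term.* For an observation $e$, put $\rho=|y_e-Z(e)|/w(e)$ and $\rho^+=|y_e-Z^+(e)|/w^+(e)$. Then
$$
\rho^+\le2(\rho+|V(e)|)/g(e).
$$
There are three cases.

- If $e$ lies in an exceptional slice, then $g(e)\ge16$, and (2.2) gives $|V(e)|\le g(e)/4$. Hence $\rho^+\le\rho/8+1/2\le\max(1,\rho)$.
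- If $e$ lies in no exceptional slice and is uncorrupted, (A.3) gives $\rho^+\le2(1/4+\sqrt\delta)\le1$.
- If $e$ lies in no exceptional slice and is corrupted, (A.3) gives $\rho^+\le10\lambda^{k/2}\max(1,\rho)$.

Only the last case can increase $\log_+\rho$. The second term thus increases by at most $(2\eta/\theta)\log(10\lambda^{k/2})\le C(\log\lambda)/\lambda$.

*The third term.* We have $Z^+/w^+=2A^+/g$. By the monotonicity in Proposition 3.1, removing $g$ can only increase the determinants. Let $s_a$ be the singular values of $M_j(A)$. The matrix $M_j(2A^+)$ has at most $r$ nonzero singular values. Since $\|V\|\le4$, its $a$th singular value is at most $2(s_a+4)$. Also,
$$
1+4(s_a+4)^2\le69(1+s_a^2).
$$
The third term therefore increases by at most $(2kr/\lambda)\log69$. Adding the three bounds proves (A.2). ∎

*Proof of (4.1).* Put $\alpha=\gamma^2(\log2)/(2k)$. By (3.4),
$$
\frac{r\log\lambda}{\lambda}\le\frac{2r}{\sqrt\lambda}\le\frac{2\gamma^2}{\sqrt{C_0}}.
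$$
Choose $C_0$ so large that $5r/\lambda\le\gamma/2$ and that the increment in (A.2), together with the tolerance $1/(\lambda n)$, is at most $\alpha$. The objective starts at zero, so induction gives
$$
L(Z_s,x^{(s)};\tau_s)\le\alpha s,\qquad 0\le s\le t. \tag{A.4}
$$

At $s=t-1$, at most $\gamma n/2$ coordinates of $x^{(s)}$ exceed $2\alpha t/\gamma$. Remove the corresponding slices from the box given by Lemma A.4 for this round. What remains is a $\gamma$-box, and on it
$$
|T-Z_t|\le\tfrac14\tau_{t-1}\exp(2k\alpha t/\gamma)\le2^{-(1-\gamma)t}\Lambda.\qquad∎
$$

## Appendix B. Running time in Theorem 4.1

By (A.4), the objective is at most $t$ in each of the first $t$ rounds. Its terms are nonnegative, so the minimizers in the reweighting step lie in $[0,nt]^{kn}$. For the same reason, the chosen weights satisfy
$$
2^{-t}\Lambda\le w(e)\le e^{nt}\Lambda,\qquad \|M_j(Z/w)\|_{\rm op}^2\le e^{\lambda t}. \tag{B.1}
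$$

The objective is convex in $x$, with Lipschitz constant at most $1+2/\theta+4kr/\lambda$ in each coordinate. It can be evaluated to any prescribed precision in polynomial time. The ellipsoid method [12] therefore carries out the reweighting step. Within the stated tolerance, each $e^{x_{ji}}$ can be taken to be a dyadic rational of polynomial length.

The fitting step takes polynomial time by tractability. An admissible set contains the unit $\ell_1$ ball, so a slightly infeasible numerical solution can be made feasible by scaling it toward zero.

In the truncation step, compute the singular value decompositions approximately, and store $Z^+$ as a core tensor and $k$ factor matrices with at most $r$ columns. Rounding the core and the factors preserves the rank bound exactly. By (B.1), a number of bits polynomial in $n,\lambda,t$ and $\log\Lambda$ meets the tolerance in (3.3). This number does not depend on the bit lengths in earlier rounds, so the whole computation takes polynomial time. ∎

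## Appendix C. Proof of Theorem 4.2

The case $p=1$ is trivial. Otherwise put $\nu=pn^{k/2}$ and $m=pN$. By the choice of the exponent in the theorem, we may assume that
$$
C_1\theta^{-2k}\log^2n\le\nu\le n^{k/2}
$$
for a constant $C_1$ as large as we wish.

Let the variables $\xi_e$ be independent, equal to $1$ or $-1$ with probability $p/2$ each, and zero otherwise. Define
$$
Q=\sup_{X\in\mathcal K_0}\Bigl|\frac1m\sum_{e\in\Omega}X(e)^2-\|X\|^2\Bigr|,\qquad
\mathcal R=\frac1m\,\mathbb E\sup_{X\in\mathcal K_0}\sum_e\xi_eX(e).
$$
The square is 2-Lipschitz on $[-1,1]$, so symmetrization and contraction [17] give $\mathbb EQ\le8\mathcal R$.

We use the following inequality of Tropp [21]. For independent centered $d\times d$ matrices $S_i$, with $d\ge2$,
$$
\mathbb E\Bigl\|\sum_iS_i\Bigr\|_{\rm op}\le C\sqrt{v\log d}+C\log d\,\Bigl(\mathbb E\max_i\|S_i\|_{\rm op}^2\Bigr)^{1/2}, \tag{C.1}
$$
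where $v$ is the larger of $\|\sum_i\mathbb ES_iS_i^T\|_{\rm op}$ and $\|\sum_i\mathbb ES_i^TS_i\|_{\rm op}$.

*Even order.* Let $k=2q$. Apply (C.1) to the square unfolding of $\xi$, viewed as the sum of its entries. Here $v=pn^q=\nu$. Duality between the nuclear and operator norms gives
$$
\mathcal R\le C(\sqrt{\nu\log n}+\log n)/\nu.
$$

*Odd order.* Let $k=2q+1$. Define $n^{2q}\times n^{2q}$ matrices $S_i$ by
$$
(S_i)_{(a,a'),(c,c')}=\xi_{iac}\,\xi_{ia'c'}\quad\text{if }(a,c)\ne(a',c'),
$$
with all other entries zero. They are independent and centered. By Cauchy–Schwarz and (3.2), every $X\in\mathcal K_0$ satisfies
$$
\Bigl(\sum_i\langle\xi_i,X_i\rangle\Bigr)^2\le n\sum_i\xi_i^TY\xi_i\le n\sum_e\xi_e^2+n^k\Bigl\|\sum_iS_i\Bigr\|_{\rm op}. \tag{C.2}
$$

A product of two entries of $S_i$ has nonzero mean only if both entries involve the same unordered pair of variables. The mean is then $p^2$. For each entry, at most two entries in its column have this property. Every row of $\mathbb ES_iS_i^T$ therefore has absolute sum at most $2p^2n^{2q}$, and the same holds for $\mathbb ES_i^TS_i$. Hence $v\le2p^2n^k=2\nu^2$.

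Let $J$ be the largest number of nonzero entries in a row or column of any matrix $(\xi_{iac})_{a,c}$. Each row and column of $S_i$ has at most $J^2$ nonzero entries, so $\|S_i\|_{\rm op}\le J^2$. The variable $J$ is a maximum of $2n^{q+1}$ binomial variables with mean $\nu/\sqrt n$. Chernoff's bound gives $(\mathbb EJ^4)^{1/4}\le C(\nu/\sqrt n+\log n)$. Combining (C.1) and (C.2), we obtain
$$
\mathcal R^2\le C\Bigl(\frac{\sqrt{\log n}}{\nu}+\frac{\log n}{n}+\frac{\log^3n}{\nu^2}\Bigr).
$$
The middle term is at most $Cn^{-1/2}\le C\nu^{-1/k}$.

*Conclusion.* In both cases, a large $C_1$ gives $\mathbb EQ\le\theta/4$. The variable $mQ$ is a supremum of sums of independent centered variables bounded by one, and each sum has variance at most $m$. The inequality of Klein and Rio [16] gives
$$
\mathbb P(mQ\ge m\,\mathbb EQ+u)\le\exp\Bigl(-\frac{u^2}{2(m+2m\,\mathbb EQ)+3u}\Bigr).
$$
Take $u=\theta m/4$. Since $m\ge\nu n$, we have $Q\le\theta/2$ with probability at least $1-e^{-n}$.

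The all-ones tensor belongs to $\mathcal K_0$, so $\bigl||\Omega|/m-1\bigr|\le Q$. Replacing $m$ by $|\Omega|$ in the definition of $Q$ therefore adds at most $Q$ to the deviation. This proves Assumption 1. ∎

## Appendix D. Proof of Theorem 4.3

As in [15], we use a second sample to repair a partial completion. The reconstruction from fibers is a cross formula of the kind used by Zhang [24].

We may assume that $p<1$, so $n$ is large. Thin the sample into two independent samples $\Omega_1,\Omega_2$ of rate $p/2$. Put
$$
u=\lceil20kr/\Delta^{k-1}\rceil,\qquad \gamma=1/(20ku).
$$
By Theorem 4.2 and Corollary 4.1, with probability at least $1-e^{-n}$ the sample $\Omega_1$ yields a tensor $\widetilde T$ equal to $T$ on a $\gamma$-box $G$. Condition on such a sample.

We use one elementary fact twice. Suppose that a space of functions has dimension at most $r$, and that each nonzero member is nonzero on a fraction at least $\Delta^{k-1}$ of its domain. Then evaluation at $u$ independent uniform points is injective with probability at least $1-1/(20k)$. Indeed, as long as the kernel is nonzero, each new point reduces its dimension with probability at least $\Delta^{k-1}$. The expected number of points needed is at most $r/\Delta^{k-1}$, and Markov's inequality applies.

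*Choosing a core.* For each $j$, draw a list $I_j$ of $u$ independent uniform indices. With probability at least $1-1/20-ku\gamma=9/10$, every $I_j$ lies in $G_j$ and restriction to $I_j$ is injective on the mode space $U_j$. Suppose that this happens.

Let $B$ be the subtensor of $T$ on $I_1\times\cdots\times I_k$. Let $F_j$ be the matrix whose columns are the mode-$j$ fibers of $T$ indexed by $\prod_{l\ne j}I_l$, and let $B_j$ consist of its rows in $I_j$.

The row space of $M_j(T)$ lies in $\bigotimes_{l\ne j}U_l$, on which restriction to $\prod_{l\ne j}I_l$ is injective. Hence the columns of $F_j$ span $U_j$. Moreover, $B_j$ and $F_j$ have the same kernel. Writing $\dagger$ for the pseudoinverse, the matrix $W_j=F_jB_j^\dagger$ therefore recovers each vector of $U_j$ from its restriction to $I_j$. Consequently,
$$
T(e)=B\bigl(W_1(e_1),\dots,W_k(e_k)\bigr), \tag{D.1}
$$
where $B$ is viewed as a multilinear form and $W_j(i)$ is the $i$th row of $W_j$.

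Using $\widetilde T$ in place of $T$ gives the correct $B$, together with matrices $\widetilde W_j$ whose rows in $G_j$ are correct. It remains to find every row of every $F_j$.

*Recovering a row.* Fix a slice $(j,i)$, and take $u$ independent uniform observations in it. Solve the linear equations
$$
B\bigl(\widetilde W_1(e_1),\dots,\omega,\dots,\widetilde W_k(e_k)\bigr)=T(e) \tag{D.2}
$$
for $\omega\in\mathbb R^u$, which occupies the $j$th argument. If there is a solution, propose $\omega^TB_j$ as the $i$th row of $F_j$.

With probability at least $19/20$, all the indices $e_l$ with $l\ne j$ lie in $G_l$. In that case $W_j(i)$ solves (D.2). The left side of (D.2) then evaluates the linear combination, with coefficients $\omega$, of the slices of $T$ indexed by $I_j$.

Such combinations lie in the row space of $M_j(T)$, which has dimension at most $r$. Every nonzero element of $\bigotimes_{l\ne j}U_l$ has relative support at least $\Delta^{k-1}$, as one sees by applying Assumption 3 one mode at a time. Thus, with probability at least $9/10$ in total, every solution of (D.2) reproduces slice $(j,i)$ of $T$, and the proposed row is correct.

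Take the most frequent proposal among $O(\log n)$ independent trials for each slice. By Chernoff's bound, all rows of all $F_j$ are then correct with probability at least $1-n^{-3}$, and (D.1) gives $T$.

*Samples and success probability.* The trials need $O(u\log n)$ independent uniform positions in each slice. The sample $\Omega_2$ contains at least this many positions in every slice with probability at least $1-n^{-3}$. Conditional on their number, the positions in a slice form a uniform subset. Independent draws can be simulated from this subset by repeating a position already used, with the appropriate probability, and otherwise taking a new one in random order.

Finally, repeat the construction for $O(\log n)$ independent choices of the lists $I_j$, and output the most frequent tensor. With probability at least $1-n^{-2}$, more than half of these choices are successful. A union bound permits reuse of $\Omega_2$ across them and gives a total failure probability of at most $1/n$. All computations after Corollary 4.1 are rational linear algebra of polynomial size. ∎
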